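# Generic equidistribution of minimal hypersurfaces in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed manifold of dimension at least eight, with a $C^\infty$-generic metric, contains an equidistributed sequence of closed minimal hypersurfaces. Each is smooth and embedded outside a set of codimension seven. In particular, their union is dense. This removes the upper dimension bound from the theorems of Irie–Marques–Neves and Marques–Neves–Song. Equidistribution also holds generically in each conformal class. The proof needs neither generic regularity nor a bumpy metrics theorem.

## 1. Introduction

Let $M^{n+1}$ be a closed connected manifold. In this paper a *minimal hypersurface* is a nonempty connected set which is the support of a stationary integral $n$-varifold, is smooth and embedded outside a closed set of Hausdorff dimension at most $n-7$, and has finite Morse index. *Generic* means residual in the $C^\infty$ topology.

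### Previous results

For $3\le n+1\le7$, Irie, Marques and Neves [IMN] proved that the union of the minimal hypersurfaces of a generic metric is dense. Marques, Neves and Song [MNS] strengthened this to equidistribution, and Gaspar and Guaraco [GG2] gave Allen–Cahn proofs. These arguments combine a Weyl law [LMN] with White's structure theorem [Wh], which applies only to smooth hypersurfaces. The extension to the singular case in higher dimensions was proposed in [IMN].

Y. Li [L] proved that for $n+1\ge8$ a generic metric has infinitely many minimal hypersurfaces. He obtained density only conditionally, assuming that the set of critical areas has empty interior for a dense set of metrics. Li and Wang [LW] proved generic smoothness and nondegeneracy for $n+1=8$, and so extended the generic theory, including density, to that dimension.

Generic regularity in dimensions 9, 10 and 11 is known for area minimizers [CMS, CMSW], but these results do not cover min-max hypersurfaces. The recent anisotropic equidistribution theorem of De Rosa and Halavati [DH] concerns dimensions 3 to 6. To my knowledge, both generic density and generic equidistribution were open in every dimension $n+1\ge9$.

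### New results

Assume from now on that $n\ge7$.

**Theorem A.** *For a generic metric $g$ on $M$ there is a sequence of minimal hypersurfaces $\Sigma_j$ such that*

$$
\lim_{R\to\infty}\frac{\sum_{j\le R}\int_{\Sigma_j}f}{\sum_{j\le R}\operatorname{area}(\Sigma_j)}=\frac1{\operatorname{Vol}(M)}\int_M f \tag{1}
$$

*for every continuous function $f$. More generally, for every continuous symmetric 2-tensor $q$,*

$$
\lim_{R\to\infty}\frac{\sum_{j\le R}\int_{\Sigma_j}\operatorname{tr}_{\Sigma_j}q}{\sum_{j\le R}\operatorname{area}(\Sigma_j)}=\frac n{n+1}\cdot\frac1{\operatorname{Vol}(M)}\int_M\operatorname{tr}_gq. \tag{2}
$$

*Statement (1) also holds for a generic metric in any given conformal class.*

As in [MNS], the sequence may contain repetitions. Combining Theorem A with [MNS] gives the following.

**Corollary.** *On every closed manifold of dimension at least three, a generic metric has an equidistributed sequence of minimal hypersurfaces. In particular, their union is dense.*

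Theorem A follows from an inequality for the widths $\omega_p$ of the volume spectrum. Let $\mathcal S$ be either the space of all smooth symmetric 2-tensors, or the subspace $C^\infty(M)g_*$ for a fixed metric $g_*$. Let $\mathcal M\subset\mathcal S$ be the open set of metrics. It is a Baire space.

The *stress* of an $n$-varifold $V$ in $(M,g)$ is the derivative of its mass with respect to the metric:

$$
\mathsf T_V(q)=\frac12\int\operatorname{tr}_Sq\;dV(x,S).
$$

The trace is taken with respect to $g$, which will be clear from the context. For $q\in\mathcal S$ and $\theta\in\mathbb R$, put

$$
\mathcal D(q,\theta)=\{g\in\mathcal M:\ \mathsf T_\Sigma(q)\le\theta\operatorname{area}(\Sigma)\text{ for every minimal hypersurface }\Sigma\text{ of }g\}.
$$

**Theorem B.** *Suppose that $\mathcal D(q,\theta)$ is dense in an open set $\mathcal O\subset\mathcal M$. If $\tau\geq 0$ and the segment from $g$ to $g+\tau q$ lies in $\mathcal O$, then*

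$$
\omega_p(g+\tau q)\le e^{\theta\tau}\omega_p(g)\qquad\text{for every }p.
$$

### The method

Our approach has a parallel in Niu's proof of generic uniqueness of isoperimetric regions in all dimensions [N]. Niu avoids the deformation theory of singular boundaries. He studies instead the first-order response of the optimal value to changes of the metric. That response is governed by the stress, and the stress identifies the boundary. We likewise avoid that deformation theory and study the widths, where the Weyl law tells us what the response must be.

For minimizers, convexity controls the response. The widths are only known to be locally Lipschitz, and a Lipschitz function can increase while being locally constant on an open dense set. So we must show that hypersurfaces which exist only for a nowhere dense set of metrics do not move the widths.

We detect such a hypersurface by finitely many balls that it meets, and attach a conformal parameter to each ball. A hypersurface that misses a ball remains minimal when that ball's parameter changes. We use this to build a min-max problem, with the parameters as extra variables, which is controlled by the finitely many *vertices* of a cube of metrics (Lemma 6). These vertices can all be chosen generic. This is the main new step.

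The use of a locally dense set of exceptional metrics in place of bumpy metrics appears in [L]. The extra variables are modelled on generating functions in symplectic topology [V].

## 2. Background

### Minimal hypersurfaces

For $k\in\mathbb N$, let $\mathcal V_k(g)$ be the set of stationary integral $n$-varifolds $V$ in $(M,g)$, including $V=0$, such that

$$
\|V\|(M)\le k,\qquad \dim\operatorname{sing}V\le n-7,\qquad \operatorname{index}(\operatorname{reg}V)\le k.
$$

The index is computed with compactly supported normal vector fields on the regular part. We use three standard facts.

**(F1) Components.** By the monotonicity formula, the number of components $\Sigma_\alpha$ of $\operatorname{spt}V$ is bounded in terms of $k$, locally uniformly in $g$. Ilmanen [I, Theorem A] proved that a connected stationary hypersurface whose singular set is $\mathcal H^{n-2}$-null has connected regular part. By the constancy theorem, $V=\sum m_\alpha|\Sigma_\alpha|$ with $m_\alpha\in\mathbb N$. Each summand lies in $\mathcal V_k(g)$.

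**(F2) Unique continuation.** Two minimal hypersurfaces $\Sigma,\Sigma'$ that coincide near a common regular point are equal. Indeed, $\operatorname{reg}\Sigma\setminus\operatorname{sing}\Sigma'$ is connected, so smooth unique continuation gives $\Sigma\subset\Sigma'$. The other inclusion follows by symmetry.

**(F3) Locality.** If $V\in\mathcal V_k(g)$ and $g'-g$ vanishes to infinite order on $\operatorname{spt}V$, then $V\in\mathcal V_k(g')$.

The next lemma is also standard; compare [Sh, L].

**Lemma 1.** *If $g_j\to g$ smoothly and $V_j\in\mathcal V_k(g_j)$, then a subsequence converges to some $V\in\mathcal V_k(g)$. The supports converge in the Hausdorff sense.*

*Proof.* Allard's compactness theorem and monotonicity give a stationary integral limit and convergence of the supports.

Among any $k+1$ disjoint balls, $\operatorname{reg}V_j$ is stable in at least one. After passing to a diagonal subsequence, there is therefore a set $Y$ of at most $k$ points with the following property: every point outside $Y$ has a neighbourhood in which $\operatorname{reg}V_j$ is stable for all large $j$.

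Apply the Schoen–Simon theorems [SS, Theorems 1 and 2], which allow varying metrics, to the supports. They give $\dim(\operatorname{sing}V\setminus Y)\le n-7$, and smooth convergence with multiplicity near $\operatorname{reg}V\setminus Y$. Since $n\ge7$, we get $\dim\operatorname{sing}V\le n-7$. Smooth convergence bounds the index of $\operatorname{reg}V\setminus Y$ by $k$. Points have zero capacity, so $\operatorname{reg}V$ has the same index. ∎

### Widths and the Allen–Cahn energy

Each width $\omega_p(g)$ is continuous in $g$ [IMN], and $\omega_p(\lambda^2g)=\lambda^n\omega_p(g)$. The Weyl law [LMN] states that, for a constant $a(n)>0$,

$$
\lim_{p\to\infty}p^{-1/(n+1)}\omega_p(g)=a(n)\operatorname{Vol}(M,g)^{n/(n+1)}. \tag{3}
$$

Fix a smooth even function $W$ which equals $(1-u^2)^2/4$ on $[-2,2]$, with $W''$ between two positive constants for $|u|\ge1$. Put $\sigma=\int_{-1}^1\sqrt{2W}$ and

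$$
E_{\varepsilon,g}(u)=\frac1\sigma\int_M\Big(\frac\varepsilon2|du|_g^2+\frac{W(u)}\varepsilon\Big)\,d\mathrm{vol}_g .
$$

For a free $\mathbb Z_2$-space $A$, let $w\in H^1(A/\mathbb Z_2;\mathbb Z_2)$ be the Čech class of the double cover. Let $c_\varepsilon(p,g)$ be the infimum of $\max_AE_{\varepsilon,g}$ over compact symmetric sets $A\subset H^1(M)\setminus\{0\}$ with $w^p\ne0$. Gaspar–Guaraco [GG1] and Dey [D, Theorems 1.1 and 1.2] proved, in all dimensions $n+1\ge3$, that

$$
\lim_{\varepsilon\to0}c_\varepsilon(p,g)=\omega_p(g). \tag{4}
$$

We also need the convergence theorem of Hutchinson–Tonegawa [HT], Tonegawa–Wickramasekera [TW] and Guaraco [Gu], which rests on [Wi]. The form with varying metrics is stated in [Ma, §2.3].

**Convergence theorem.** *Let $g_j\to g$ smoothly and $\varepsilon_j\to0$. Let $u_j$ be critical points of $E_{\varepsilon_j,g_j}$ with $|u_j|\le1$ and with uniformly bounded energy and Morse index. Along a subsequence, the varifolds*

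$$
\varphi\mapsto\frac1\sigma\int\varepsilon_j|du_j|_{g_j}^2\,\varphi(x,\ker du_j)\,d\mathrm{vol}_{g_j}
$$

*converge to a stationary integral varifold $V$ in $(M,g)$ with $\dim\operatorname{sing}V\le n-7$. Moreover, $\frac{\varepsilon_j}2|du_j|_{g_j}^2-W(u_j)/\varepsilon_j\to0$ in $L^1$.*

The index bound below is due to Gaspar [G] for a fixed metric. We include his argument to show that the metric may vary.

**Lemma 2.** *If the energies and indices of the $u_j$ are at most $k$, then $V\in\mathcal V_k(g)$. If $q_j\to q$ uniformly, then*

$$
\frac d{ds}\Big|_{s=0}E_{\varepsilon_j,g_j+sq_j}(u_j)\longrightarrow\mathsf T_V(q). \tag{5}
$$

*Proof.* Let $g_{j,s}\to g_s$ be smoothly converging paths of metrics with $g_{j,0}=g_j$. Let $\nu$ be the $g$-unit conormal of a hyperplane. Put $b_s=|\nu|_{g_s}$ and $J_s=d\mathrm{vol}_{g_s}/d\mathrm{vol}_g$. The convergence theorem gives

$$
E_{\varepsilon_j,g_{j,s}}(u_j)\longrightarrow\int\tfrac12(1+b_s^2)J_s\,dV,
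$$

together with all derivatives in $s$. At $s=0$ this gives the mass bound. The first derivative gives (5), since $\operatorname{tr}_gq-q(\nu,\nu)=\operatorname{tr}_Sq$.

Suppose the second variation of $V$ is negative definite on a $(k+1)$-dimensional space of compactly supported normal fields on $\operatorname{reg}V$. Extend these linearly to fields $X$ on $M$ which vanish near $\operatorname{sing}V$ and satisfy $\nabla_\nu X=0$ on $\operatorname{reg}V$. Let $\Phi_s$ be the flow of $X$, and take $g_{j,s}=\Phi_s^*g_j$. Then

$$
E_{\varepsilon_j,g_{j,s}}(u_j)=E_{\varepsilon_j,g_j}(u_j\circ\Phi_s^{-1}).
$$

Since $u_j$ is critical, the second derivative at $s=0$ is the Hessian of the energy evaluated on $du_j(X)$.

The mass of $(\Phi_s)_\#V$ is $\int b_sJ_s\,dV$. It differs from the limit above by $\frac12\int(b_s-1)^2J_s\,dV$, which is $O(s^4)$ because $\nabla_\nu X=0$. So the Hessians, as quadratic forms in $X$, converge to a negative definite form. This contradicts $\operatorname{index}(u_j)\le k$. ∎

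## 3. Min-max with extra variables

Let $Y$ be a manifold and $0\neq\alpha\in H^p(Y;\mathbb Z_2)$. For a continuous function $f$ on $Y$, put

$$
c(f)=\inf\{\lambda:\ \alpha|_{\{f<\lambda\}}\ne0\}.
$$

This is monotone in $f$ and 1-Lipschitz for the supremum norm.

**Lemma 3.** *Let $f:[a_0,a_1]\times Y\to\mathbb R$ be smooth, with $\{f\le k\}$ compact and $\sup_ac(f_a)<k$. Suppose that $\partial_af(a,y)<\beta$ whenever $y$ is a critical point of $f_a$ of index at most $p$ with $f_a(y)\le k$. Then*

$$
c(f_{a_1})\le c(f_{a_0})+\beta(a_1-a_0).
$$

*Proof.* Take a bounded embedding $\iota:Y\to\mathbb R^d$ and add $\langle z,\iota\rangle$ to $f$. For small $z$ the hypotheses persist with a slightly smaller $k$. This follows from compactness, because a limit of critical points of index at most $p$ has index at most $p$. By the theorems of Sard and Fubini, for almost every $z$ the perturbed function $f_a$ is Morse for almost every $a$. Since we may let $z\to0$ at the end, we can assume that $f$ itself has this property.

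The function $c(a)=c(f_a)$ is Lipschitz, since $\partial_af$ is bounded on $\{f\le k\}$. If $f_a$ is Morse, it has a critical point of index $p$ at level $c(a)$. Indeed, the definition of $c$ and the exact sequence of the pair give

$$
H^p\big(\{f_a<c(a)+\delta\},\{f_a<c(a)-\delta\}\big)\ne0\quad\text{for all }\delta>0.
$$

Fix $a$ such that $f_a$ is Morse and $c'(a)$ exists. For $a'$ near $a$, the critical points of $f_{a'}$ in $\{f_{a'}\le k\}$ are nondegenerate and lie on finitely many smooth branches. One branch $y(\cdot)$ of index $p$ satisfies $c(a')=f(a',y(a'))$ along a sequence $a'\to a$ with $a'\neq a$. Hence $c'(a)=\partial_af(a,y(a))<\beta$. Integrating proves the lemma. ∎

Fix $p$. Let $L_m$ be the span of the first $m>p$ Laplace eigenfunctions of a fixed metric, and let $\pi_m:H^1(M)\to L_m$ be the orthogonal projection. On $Y_m=(L_m\setminus\{0\})/\pm$ we use the class $\alpha=w^p$. Then

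$$
\lim_{m\to\infty}c(E_{\varepsilon,g}|_{Y_m})=c_\varepsilon(p,g). \tag{6}
$$

To see "$\ge$", note that a class which is nonzero on an open subset of $Y_m$ is nonzero on a compact polyhedron in it. To see "$\le$", note that the odd maps $\pi_m$ converge to the identity uniformly on compact subsets of $H^1(M)$.

Let $Z\subset\mathbb R^N$ be a bounded open box containing $0$. Let $P:Z\to[0,\infty)$ be smooth and proper, with $P(0)=0$. Given a smooth family of metrics $\gamma(t)$, $t\in\overline Z$, and a smooth function $\psi:\overline Z\to[0,1]$, define

$$
f_{\varepsilon,m}(u,t)=E_{\varepsilon,\gamma(t)}(u)+P(t)+\psi(t)\quad\text{on }Y_m\times Z.
$$

Using the pullback of $w^p$, set

$$
\Omega(\gamma,\psi)=\limsup_{\varepsilon\to0}\ \limsup_{m\to\infty}\ c(f_{\varepsilon,m}).
$$

Restricting to $t=0$, and using (4) and (6), gives

$$
\Omega(\gamma,\psi)\le\omega_p(\gamma(0))+\psi(0). \tag{7}
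$$

Projecting to $Y_m$ gives

$$
\Omega(\gamma,\psi)\ge\omega_p(g)\qquad\text{if }\gamma\equiv g. \tag{8}
$$

Now fix a metric $g_0$ and an integer $k$ with

$$
k\ge p,\qquad k>2\omega_p(g_0)+1. \tag{9}
$$

Call $g$ *controlled* if $E_{\varepsilon,g}\le2E_{\varepsilon,g_0}$ for all $\varepsilon$. All metrics near $g_0$ are controlled.

Consider data $(\gamma_a,\psi_a)$ as above, depending smoothly on $a\in[a_0,a_1]$. Call $(a,t,V)$ *balanced* if $t\in Z$, $V\in\mathcal V_k(\gamma_a(t))$, and

$$
\mathsf T_V\big(\partial_{t_i}\gamma_a(t)\big)+\partial_{t_i}(P+\psi_a)(t)=0\qquad(1\le i\le N).
$$

**Lemma 4.** *Suppose that every $\gamma_a(0)$ is controlled, and that every balanced triple satisfies*

$$
\mathsf T_V\big(\partial_a\gamma_a(t)\big)+\partial_a\psi_a(t)\le\beta.
$$

*Then $\Omega(\gamma_{a_1},\psi_{a_1})\le\Omega(\gamma_{a_0},\psi_{a_0})+\beta(a_1-a_0)$.*

*Proof.* Write $f=f_{a,\varepsilon,m}$ for the corresponding functions. For small $\varepsilon$ and then large $m$,

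$$
\sup_ac(f_{a,\varepsilon,m})\le2c(E_{\varepsilon,g_0}|_{Y_m})+1<k.
$$

For small $\varepsilon$ the energy of $u=0$ exceeds $k$. Since the energy is coercive and $P$ is proper, the set $\{f\le k\}$ is compact in $[a_0,a_1]\times Y_m\times Z$.

Suppose the conclusion fails. Then it also fails for some $\beta'>\beta$. By Lemma 3, there are arbitrarily small $\varepsilon$ for which, for infinitely many $m$, some point $(a_m,u_m,t_m)$ satisfies

$$
f\le k,\qquad d_{(u,t)}f=0,\qquad \operatorname{index}\le p,\qquad \partial_af\ge\beta'. \tag{10}
$$

In particular, the Hessian in the variable $u\in L_m$ alone has index at most $p$.

Fix such an $\varepsilon$ and let $m\to\infty$. Along a subsequence, $(a_m,t_m)\to(a,t)$ with $P(t)\le k$, and $u_m\to u$ weakly in $H^1$, strongly in $L^2$ and almost everywhere. Test the equation for $u_m$ with $u_m-\pi_mu$. Since $W'(u_m)$ is bounded in $L^2$, this shows that $u_m\to u$ strongly in $H^1$.

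Testing with $\pi_m\varphi$, for $\varphi\in H^1$, now shows that $u$ is critical for $E_{\varepsilon,\gamma_a(t)}$. So $u$ is smooth, and $|u|\le1$ by the maximum principle. Its index is at most $p$. Otherwise, since $W''(u_m)\to W''(u)$ boundedly almost everywhere, $\pi_m$ would map a negative subspace of dimension $p+1$ to a negative subspace of the same dimension for large $m$. The energy bound and the conditions on $\partial_tf$ and $\partial_af$ in (10) pass to the limit by strong convergence.

Finally let $\varepsilon\to0$. The parameters stay in the compact set $[a_0,a_1]\times\{P\le k\}$. By Lemma 2, a subsequence yields a balanced triple with $\mathsf T_V(\partial_a\gamma_a)+\partial_a\psi_a\ge\beta'$. This is a contradiction. ∎

## 4. Two geometric lemmas

A *ball* means a small open geodesic ball of a fixed background metric. A varifold *hits* a finite family of balls if its support meets the closure of every ball in the family.

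### Detecting a hypersurface by balls

Fix $q\in\mathcal S$ and $\theta\in\mathbb R$. Write $\mathcal D=\mathcal D(q,\theta)$ and

$$
D(g,V)=\mathsf T_V(q)-\theta\|V\|(M).
$$

The function $D$ is continuous in $(g,V)$. By (F1), $g\in\mathcal D$ if and only if $D(g,V)\le0$ for all $V\in\bigcup_k\mathcal V_k(g)$. Thus the complement of $\mathcal D$ is the union over $k$ of the sets

$$
\{g:\ D(g,V)\ge1/k\text{ for some }V\in\mathcal V_k(g)\}.
$$

These are closed by Lemma 1, so $\mathcal D$ is a $G_\delta$ set.

**Lemma 5.** *Let $V\in\mathcal V_k(g_0)$ with $D(g_0,V)>0$. There are a finite family of balls centred on $\operatorname{spt}V$ and a neighbourhood $\mathcal U$ of $g_0$ such that, for $g\in\mathcal U\cap\mathcal D$, no element of $\mathcal V_k(g)$ hits the family.*

*Proof.* Choose a component $\Sigma$ of $\operatorname{spt}V$ with $D(g_0,|\Sigma|)>0$. For each large $j$, cover $\Sigma$ by finitely many balls of radius $1/j$ centred on $\Sigma$. If the lemma fails, there are $g_j\in\mathcal D$ with $g_j\to g_0$, and $V_j\in\mathcal V_k(g_j)$ hitting the $j$-th family.

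Decompose $V_j=\sum_\alpha V_j^\alpha$ into components as in (F1). Along a subsequence the number of components is constant, and $V_j^\alpha\to V^\alpha\in\mathcal V_k(g_0)$. By Hausdorff convergence, the supports of the $V^\alpha$ are connected and cover $\Sigma$.

One of these finitely many closed sets contains a nonempty open subset of $\operatorname{reg}\Sigma$. That subset contains a regular point of the corresponding $V^\alpha$. By (F2) and (F1), $V^\alpha$ is a positive multiple of $|\Sigma|$. Hence $D(g_0,V^\alpha)>0$. But $D(g_j,V_j^\alpha)\le0$ for all $j$, a contradiction. ∎

### The cube lemma

Let $B_1,\dots,B_N$ be balls, possibly overlapping or repeated. Partition the indices into nonempty sets $I_1,\dots,I_J$, which we regard as families of balls. Choose smooth functions $h_i:M\to[0,1]$ with $\{h_i>0\}=B_i$. Each $h_i$ vanishes to infinite order on $M\setminus B_i$. For a metric $g$ and $t\in\mathbb R^N$, put

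$$
g^t=\exp\Big(\frac2n\sum_it_ih_i\Big)g,\qquad H_i(V)=\int h_i\,d\|V\|.
$$

Then $\mathsf T_V(\partial_{t_i}g^t)=H_i(V)$. Also $H_i(V)=0$ exactly when $\operatorname{spt}V\cap B_i=\emptyset$.

Fix $r>0$. For each $\rho\in(0,r)$, choose two smooth functions:

- a proper function $b:(-\rho,r+\rho)\to[0,\infty)$, which is nonincreasing on $(-\rho,0]$ and zero on $[0,r+\rho/2]$;
- a function $\chi:\mathbb R\to[0,1]$ with $\chi'<0$ on $(-\infty,r+\rho/2)$, $\chi=0$ on $[r+\rho/2,\infty)$, $\chi(r)\ge\frac12$, and $|\chi'|\le\rho$ on $[0,r]$.

So $\chi$ decreases very slowly on $[0,r]$ and then drops to zero. Define

$$
Z=(-\rho,r+\rho)^N,\qquad P(t)=\sum_ib(t_i),\qquad \psi(t)=\frac1J\sum_{\mu=1}^J\prod_{i\in I_\mu}\chi(t_i). \tag{11}
$$

**Lemma 6.** *Assume (9), and let $g$ be controlled. Suppose that, for every vertex $v\in\{0,r\}^N$, no element of $\mathcal V_k(g^v)$ hits any of the families $I_\mu$. Then for all sufficiently small $\rho$,*

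$$
\Omega(t\mapsto g^t,\ \psi)\le\omega_p(g).
$$

*Proof.* Consider $\gamma_a(t)=g^t$ and $\psi_a=a\psi$ for $0<a\le1$. A balanced triple satisfies

$$
H_i(V)=-b'(t_i)-a\,\partial_i\psi(t)\qquad(1\le i\le N). \tag{12}
$$

We claim that for small $\rho$, every balanced triple has $\psi(t)=0$.

Suppose a balanced triple has $\psi(t)>0$. Then the product over some $I_\mu$ in (11) is positive. For $i\in I_\mu$ we have $t_i<r+\rho/2$, so $b'(t_i)\le0$ and $\partial_i\psi(t)<0$. By (12), $H_i(V)>0$. Therefore

$$
V\text{ hits }I_\mu. \tag{13}
$$

For every index $i\in\{1,\dots,N\}$, equation (12) also gives

$$
t_i\in[0,r]\quad\Longrightarrow\quad H_i(V)\le\rho. \tag{14}
$$

Suppose such triples exist along a sequence $\rho\to0$. Pass to a subsequence with $\mu$ fixed. Lemma 1 gives limits $t^*\in[0,r]^N$ and $V^*\in\mathcal V_k(g^{t^*})$. By (13) and Hausdorff convergence, $V^*$ hits $I_\mu$. By (14), $\operatorname{spt}V^*$ misses the open ball $B_i$ whenever $0<t_i^*<r$.

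Replace each coordinate $t_i^*\in(0,r)$ by $0$. This gives a vertex $v$ such that $g^v-g^{t^*}$ vanishes to infinite order on $\operatorname{spt}V^*$. By (F3), $V^*\in\mathcal V_k(g^v)$. This contradicts the hypothesis, and the claim follows.

We have $\partial_a\gamma_a=0$ and $\partial_a\psi_a=\psi$. So Lemma 4 applies with $\beta=0$ on $[a_0,1]$, for any $a_0\in(0,1)$. Together with (7), it gives

$$
\Omega(g^t,\psi)\le\Omega(g^t,a_0\psi)\le\omega_p(g)+a_0.
$$

Let $a_0\to0$. ∎

## 5. Proof of Theorem B

Fix $p$, a metric $g_0\in\mathcal O$, and $\eta>0$. We will find $\tau_0>0$ such that

$$
e^{-\theta\tau}\omega_p(g_0+\tau q)\le\omega_p(g_0)+2\eta\tau\qquad(0<\tau\le\tau_0). \tag{15}
$$

This suffices. Along any segment in $\mathcal O$, it shows that the continuous function $s\mapsto e^{-\theta s}\omega_p(g+sq)$ has nonpositive upper right Dini derivative at every point. Such a function is nonincreasing.

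**Step 1: choice of the balls.** Choose $k$ as in (9). By Lemma 1, the set

$$
K=\{V\in\mathcal V_k(g_0):D(g_0,V)\ge\eta\}
$$

is compact. For each $V\in K$, Lemma 5 gives a family of balls. The corresponding numbers $H_i(V)$ are all positive, and this is an open condition on $V$. Hence there are finitely many such families $I_1,\dots,I_J$ and a number $\kappa>0$ such that

$$
\max_\mu\min_{i\in I_\mu}H_i(V)>\kappa\qquad\text{for all }V\in K.
$$

We use disjoint index sets, and let $N$ be the total number of balls.

There is an open neighbourhood $\mathcal U\subset\mathcal O$ of $g_0$, consisting of controlled metrics, with the following properties.

**(a)** If $g\in\mathcal U\cap\mathcal D$, then no element of $\mathcal V_k(g)$ hits any $I_\mu$.

**(b)** If $g\in\mathcal U$ and $V\in\mathcal V_k(g)$, then either $D(g,V)<\eta$, or there is a $\mu$ with $H_i(V)>\kappa$ for all $i\in I_\mu$.

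Property (a) comes from Lemma 5. The alternative in (b) is an open condition on $(g,V)$ which holds when $g=g_0$, so it holds nearby by Lemma 1.

If $K$ is empty, take $N=0$, let $Z$ be a point, and put $P=\psi=0$. Then only the first alternative in (b) occurs. In that case condition (17) below is omitted, and (18) follows from (7).

**Step 2: choice of the constants.** Put

$$
g^{t,\tau}=e^{\phi}(g+\tau q),\qquad \phi=\frac2n\Big(\sum_it_ih_i-\theta\tau\Big).
$$

These tensors lie in $\mathcal S$ for either choice of $\mathcal S$. For $V\in\mathcal V_k(g^{t,\tau})$,

$$
\mathsf T_V(\partial_{t_i}g^{t,\tau})=H_i(V),\qquad 
\mathsf T_V(\partial_\tau g^{t,\tau})=D(g^{t,\tau},V)+\mathsf T_V\big((e^\phi-1)q\big).
$$

Masses are at most $k$. So we can choose $r,\tau_0,C>0$ and an open neighbourhood $\mathcal U'$ of $g_0$ with the following property. For $g\in\mathcal U'$, $t\in[-r,2r]^N$ and $\tau\in[0,\tau_0]$, we have $g^{t,\tau}\in\mathcal U$ and

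$$
\mathsf T_V(\partial_\tau g^{t,\tau})\le D(g^{t,\tau},V)+\eta\le C\qquad\text{for all }V\in\mathcal V_k(g^{t,\tau}). \tag{16}
$$

Decrease $\tau_0$ so that

$$
C\tau_0\le\min\{\kappa r,\ 2^{-N}/J\}. \tag{17}
$$

These constants do not depend on $g\in\mathcal U'$.

**Step 3: a cube with vertices in $\mathcal D$.** The set $\mathcal D\cap\mathcal O$ is a dense $G_\delta$ in $\mathcal O$. For each $v\in\{0,r\}^N$, the map $g\mapsto g^{v,0}$ is a homeomorphism of $\mathcal M$ which sends $\mathcal U'$ into $\mathcal U$. By Baire's theorem, a dense set of $g\in\mathcal U'$ satisfies $g^{v,0}\in\mathcal D$ for all vertices $v$.

Fix such a $g$, and take $Z,P,\psi$ from (11). By (a) and Lemma 6, for all small $\rho$,

$$
\Omega(t\mapsto g^{t,0},\ \psi)\le\omega_p(g). \tag{18}
$$

**Step 4: deformation in the direction $q$.** Fix $\tau\in(0,\tau_0]$. For $a\in[0,1]$, put

$$
\gamma_a(t)=g^{(1-a)t,\,a\tau},\qquad\psi_a=(1-a)\psi.
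$$

Let $t\in Z$ and $V\in\mathcal V_k(\gamma_a(t))$. By (16), the quantity $\Delta=\mathsf T_V(\partial_a\gamma_a)+\partial_a\psi_a$ satisfies

$$
\Delta\le\tau\big(D(\gamma_a(t),V)+\eta\big)-\sum_it_iH_i(V)-\psi(t).
$$

Each term $t_iH_i(V)$ is at least $-k\rho$. By (b), one of three cases occurs.

1. $D(\gamma_a(t),V)<\eta$. Then $\Delta\le2\eta\tau+Nk\rho$.
2. For some $\mu$, we have $H_i(V)>\kappa$ for all $i\in I_\mu$, and $t_i>r$ for some $i\in I_\mu$. Then $\Delta\le C\tau-\kappa r+Nk\rho$.
3. For some $\mu$, we have $t_i\le r$ for all $i\in I_\mu$. Then $\psi(t)\ge2^{-N}/J$, so $\Delta\le C\tau-2^{-N}/J+Nk\rho$.

By (17), $\Delta\le2\eta\tau+Nk\rho$ in every case. The family $\gamma_1$ is constant and equal to $g^{0,\tau}$. So (8), Lemma 4 and (18) give

$$
e^{-\theta\tau}\omega_p(g+\tau q)=\omega_p(g^{0,\tau})\le\Omega(\gamma_1,0)\le\omega_p(g)+2\eta\tau+Nk\rho.
$$

Let $\rho\to0$. Then let $g\to g_0$ through the dense set from Step 3. Since $\tau_0$ does not depend on $g$, continuity of $\omega_p$ gives (15). ∎

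## 6. Proof of Theorem A

Put

$$
A_g(q)=\frac n{2(n+1)\operatorname{Vol}(M,g)}\int_M\operatorname{tr}_gq\;d\mathrm{vol}_g.
$$

For $q\in\mathcal S$ and $\theta\in\mathbb R$, we claim that

$$
\mathcal N(q,\theta)=\{g\in\mathcal D(q,\theta):A_g(q)>\theta\}
$$

is nowhere dense in $\mathcal M$.

Suppose it is dense in a nonempty open set $\mathcal O$, and take $g\in\mathcal O\cap\mathcal N(q,\theta)$. Theorem B and the Weyl law (3) give

$$
\operatorname{Vol}(M,g+\tau q)^{n/(n+1)}\le e^{\theta\tau}\operatorname{Vol}(M,g)^{n/(n+1)}
$$

for all small $\tau\ge0$. Differentiating at $\tau=0$ gives $A_g(q)\le\theta$, a contradiction. This proves the claim.

Let $q_1,q_2,\dots$ be dense in $\mathcal S$. The metrics outside all the sets $\mathcal N(q_i,\theta)$, with $\theta\in\mathbb Q$, form a residual subset of $\mathcal M$. Fix such a metric $g$. Then

$$
\sup_\Sigma\frac{\mathsf T_\Sigma(q)}{\operatorname{area}(\Sigma)}\ge A_g(q) \tag{19}
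$$

for $q=q_1,q_2,\dots$, where $\Sigma$ ranges over the minimal hypersurfaces of $g$. The linear functionals $\mathsf T_\Sigma/\operatorname{area}(\Sigma)$ and $A_g$ are uniformly bounded with respect to the $C^0$ norm. Hence (19) holds for all $q\in\mathcal S$.

By (19) and the separation theorem in $\mathbb R^j$, the vector $(A_g(q_i))_{i\le j}$ lies in the closed convex hull of the vectors $(\mathsf T_\Sigma(q_i)/\operatorname{area}(\Sigma))_{i\le j}$. Approximate it by a finite convex combination with weights $\lambda_\Sigma$. Then approximate the numbers $\lambda_\Sigma/\operatorname{area}(\Sigma)$ by positive rationals and clear denominators. This gives a finite list $\mathcal B_j$ of minimal hypersurfaces, with repetitions and with total area $\Lambda_j$, such that

$$
\Big|\frac1{\Lambda_j}\sum_{\Sigma\in\mathcal B_j}\mathsf T_\Sigma(q_i)-A_g(q_i)\Big|<\frac1j\qquad(i\le j). \tag{20}
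$$

We concatenate these lists as in [MNS]. Write out $\mathcal B_1$ a total of $R_1$ times, then $\mathcal B_2$ a total of $R_2$ times, and so on, where $R_j\Lambda_j\ge j(1+\Lambda_{j+1})$.

An initial segment of the resulting sequence consists of complete lists and at most one incomplete list. As the segment grows, its total area tends to infinity, and the fraction of that area in the incomplete list tends to zero. So (20) gives

$$
\frac{\sum_{j\le R}\mathsf T_{\Sigma_j}(q_i)}{\sum_{j\le R}\operatorname{area}(\Sigma_j)}\longrightarrow A_g(q_i)\qquad\text{for every }i.
$$

By uniform boundedness, the same limit holds for every $q$ in the $C^0$ closure of $\mathcal S$.

When $\mathcal S$ is the space of all smooth symmetric 2-tensors, this is (2). For either choice of $\mathcal S$, taking $q=fg$ gives (1). ∎
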